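# Hot spots of convex bodies in low dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ there is a convex body whose first nonconstant Neumann eigenfunction has a nondegenerate interior local maximum. This range of dimensions is optimal. In every dimension $d\ge 13$ there is a convex body on which this eigenfunction attains its global maximum and its global minimum only in the interior. Convex counterexamples to the hot spots conjecture were previously known only in unspecified, sufficiently high dimensions.

## 1. Introduction

A *convex body* is a bounded open convex set $\Omega\subset\mathbb R^d$. We write $\mu$ for its first positive Neumann eigenvalue, and call a corresponding eigenfunction a *first eigenfunction*. Rauch's hot spots conjecture asserts that first eigenfunctions attain their extrema on the boundary. The version for convex bodies in all dimensions is due to Kawohl [Ka]; see also [BB].

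**Previous results.** The conjecture fails for some planar domains with holes [BW]. Judge and Mondal [JM] proved that on a triangle a first eigenfunction has no interior critical point. The preprint [O] proves the same for all smooth simply connected planar domains. From it, Bañuelos [B] deduces that on simply connected planar Lipschitz domains there are no strict interior local extrema and the conjecture holds.

In higher dimensions the conjecture is known for special classes of domains [Ka, CLW, KR]. Atar and Burdzy [AB] constructed a nonconvex starlike counterexample in $\mathbb R^3$. For convex bodies, the best negative result is that of de Dios Pont [D]: the conjecture fails for all sufficiently large $d$. That proof passes to the limit $d\to\infty$. It gives no value of $d$, and its author notes that tracking the constants would likely give a dimension too large to be of practical interest. To our knowledge, no convex example with even an interior critical point was known in any specified dimension.

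We prove the following.

**Theorem 1.** *For every $d\ge3$ there is a convex body in $\mathbb R^d$ such that $\mu$ is simple and a first eigenfunction has a nondegenerate local maximum at an interior point.*

**Theorem 2.** *For every $d\ge13$ there is a convex body $\Omega\subset\mathbb R^d$ such that $\mu$ is simple and a first eigenfunction $u$ satisfies*
$$\min_{\overline\Omega}u<\min_{\partial\Omega}u\le\max_{\partial\Omega}u<\max_{\overline\Omega}u .$$

By (F2) below, both conclusions are stable under small perturbations in the Hausdorff metric. So the bodies may be taken to be polytopes, or smooth and strictly convex.

Theorem 1 shows that the theorems of [JM] and [O] do not extend to convex bodies in any dimension above two. The question about *global* extrema of convex bodies remains open for $3\le d\le12$. Our proofs do not use the results just quoted.

**The method.** Suppose a body is conical near a boundary critical point of $u$. We intersect it with a slightly narrower cone, tilted by an angle of order $\eta$, and cut off the new tip at distance $e^{-s/\eta}$. The body is still convex and has the original cone at its new tip. The Hessian of $u$ at the tip, however, has changed by an amount of order one: it has evolved for time $s$ under an explicit linear differential equation. Iterating this operation turns the problem into a finite-dimensional control problem. We steer the Hessian until it degenerates in all directions pointing into the body, and then use smaller terms to place a maximum in the interior.

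Expansion at a vertex is a basic tool in [JM]. The ideas of perturbing a degenerate maximum and of using extra dimensions as a weight appear in [D]. The only numerical input in this paper is the value of five elementary integrals in §4.3.

## 2. Steering the Hessian

### 2.1. Standard facts

Boundary conditions are meant in the weak sense, and $\nu$ is the outward normal. Functions on varying domains are said to converge uniformly if suitable extensions do. Closed convex sets are $\mathrm{RCD}(0,d)$ spaces, so the next two facts are special cases of general results.

**(F1)** (Moser's estimate and the gradient estimate of [J].) Let $K\subset\mathbb R^d$ be open and convex, and let $B_r,B_{2r}$ be balls centred at the same point of $\overline K$. Suppose $\Delta v+\lambda v=f$ in $K\cap B_{2r}$, with $0\le\lambda r^2\le1$ and the Neumann condition on $\partial K\cap B_{2r}$. Then
$$\sup_{K\cap B_r}\big(|v|+r|\nabla v|\big)\le C_d\Big[\Big(\tfrac1{|K\cap B_{2r}|}\int_{K\cap B_{2r}}v^2\Big)^{1/2}+r^2\sup|f|\Big].$$

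**(F2)** ([GMS] together with (F1).) If convex bodies converge to a convex body in the Hausdorff metric, their Neumann eigenvalues converge. Normalised eigenfunctions of a simple limiting eigenvalue converge uniformly, up to sign. The same holds if the bodies collapse to a lower-dimensional convex body, provided their normalised volume measures converge weakly to its normalised volume measure.

Taking difference quotients gives a consequence.

**(F3)** Where a body is a cylinder in the variables $x$, all $x$-derivatives of an eigenfunction solve the same Neumann problem. Hence (F1) applies to them. In (F2) they converge locally uniformly in any fixed ball in which all the bodies are such cylinders.

### 2.2. Model cones and states

Write $X=(x,Y)\in\mathbb R^m\times\mathbb R^n=\mathbb R^d$, with $d\ge3$. Let $D\subset\mathbb R^2$ be an equilateral triangle with centre $0$ and inradius $1$, and let $g$ be its gauge, so that $D=\{g<1\}$. We use three model cones $K=\mathbb R^m\times\mathcal C$. Each carries a space $\mathcal Q$ of quadratic forms satisfying the Neumann condition on $\partial K$.

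| Model | $\mathcal C$ | elements of $\mathcal Q$ |
|---|---|---|
| (H) | $\{y>0\}$ | $\frac12\sum a_ix_i^2+\frac12cy^2$ |
| (Q) | $\{y_1>0,\ y_2>0\}$ | $\frac12\sum a_ix_i^2+\frac12(c_1y_1^2+c_2y_2^2)$ |
| (T) | $\{(z,y)\in\mathbb R^2\times\mathbb R: g(z)<\theta y\}$ | $\frac12\sum a_ix_i^2+\frac c6\lvert Y\rvert^2$ |

In (H) we also write $y_1=y$ and $c_1=c$. In (T), $\theta>0$ is small. Let $G$ be the group generated by the reflections $x_i\mapsto-x_i$ and, in (T), the symmetries of $D$. Let $\mathcal H\subset\mathcal Q$ consist of the harmonic forms, and put $\Sigma=K\cap S^{d-1}$.

*The only $G$-invariant homogeneous Neumann harmonic functions on $K$ of degree in $[0,3)$ are the constants and the elements of $\mathcal H$.*

For (H) and (Q) this follows by reflection. For (T), expand in the Neumann eigenfunctions of $\mathcal C\cap S^2$, whose positive eigenvalues tend to infinity as $\theta\to0$. This shows that every Neumann harmonic function on $K$ of at most cubic growth is radial in $Y$. It is therefore a harmonic polynomial.

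A *state* is a form $q\in\mathcal Q$ with $\Delta q=1$. We identify it with its list of coefficients, whose sum is $1$. A convex body $\Omega$ *realises* $q$ if:

- $\Omega$ is $G$-invariant and coincides with $K$ near $0$;
- $\mu$ is simple, and the first eigenfunction $u$ is $G$-invariant with $u(0)\ne0$;
- the function $w=(1-u/u(0))/\mu$ equals $q+o(|X|^2)$ near $0$.

Note that $\Delta w=1-\mu w$. By separation of variables, the first two conditions imply the third for some state $q$. We call $\Omega$ *peaked* if moreover $q$ is positive definite and $w>0$ on $\overline\Omega\setminus\{0\}$. We translate bodies freely to put a new vertex at $0$.

### 2.3. Tilting

A *tilt* is a family of convex cones $K_\eta\subset K$, for small $\eta>0$, of the following form.

- In (H) and (Q), $K_\eta=\{y_k>\eta\varphi_k\text{ for all }k\}$. Here $\varphi_k$ is a norm in the coordinates other than $y_k$, even in each $x_i$.
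- In (T), $K_\eta=\{y>g(z)/\theta+\eta\varphi(x,z)\}$. Here $\varphi\ge0$ is convex, $G$-invariant and positively homogeneous of degree one.

In each case $K_\eta$ is the image of $K$ under a homogeneous map that differs from the identity by $O(\eta)$ in Lipschitz norm. For $q\in\mathcal Q$, the derivative $\partial_\nu q$ on $\partial K_\eta$, transported to $\partial K$, equals $\eta S_q+O(\eta^2|X|)$, where
$$
\begin{aligned}
S_q&=\nabla q\cdot\nabla\varphi_k-c_k\varphi_k&&\text{on the face }y_k=0\text{ in (H), (Q)},\\
S_q\,d\sigma&=\textstyle\sum_i(a_i-\frac c3)\,x_i\,\partial_{x_i}\varphi\;dx\,dz&&\text{in (T)}.
\end{aligned}\tag{1}
$$
For the second formula, subtract $\frac c6|X|^2$, which satisfies the Neumann condition on every cone.

Define $M:\mathcal Q\to\mathcal H$ by
$$(d+2)\int_\Sigma Z\,Mq=\int_{\partial\Sigma}Z\,S_q\qquad(Z\in\mathcal H).\tag{2}$$
Then $M|X|^2=0$. The *flow* of the tilt is $q_s=e^{-sM}q$. It takes states to states.

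Let $\Omega$ realise $q$. Put $\Omega_\eta=\Omega\cap K_\eta$ and $\Sigma_\eta=K_\eta\cap S^{d-1}$. By (F2), $\Omega_\eta$ has a simple first eigenvalue $\mu_\eta$, with a $G$-invariant eigenfunction $u_\eta$ normalised by $u_\eta(0)=1$. The functions $w_\eta=(1-u_\eta)/\mu_\eta$ converge uniformly to $w$.

**Lemma 1.** *In a fixed ball about $0$, uniformly in small $\eta$,*
$$w_\eta=\frac{|X|^2}{2d}+\sum_{j=1}^{\dim\mathcal H}A_j^\eta H_j^\eta+O(|X|^{5/2}).\tag{3}$$
*Here $H_j^\eta$ is Neumann harmonic on $K_\eta$ and homogeneous of degree $2+\eta m_j^\eta$. There are $Z_j^\eta\in\mathcal H$ with $\|H_j^\eta-Z_j^\eta\|_{H^1(\Sigma_\eta)}\le C\eta$. Every sequence $\eta\to0$ has a subsequence along which $(A_j^\eta,m_j^\eta,Z_j^\eta)\to(A_j,m_j,Z_j)$, where*
$$MZ_j=m_jZ_j,\qquad q=\frac{|X|^2}{2d}+\sum_jA_jZ_j .$$

*Proof.* The $G$-invariant Neumann eigenvalues of $\Sigma_\eta$ and $\Sigma$ agree up to factors $1+O(\eta)$. So exactly $\dim\mathcal H$ of them have the form $\lambda_j^\eta=2d+O(\eta)$, and all other nonzero ones correspond to degrees at least $5/2$. Let $H_j^\eta$ be the homogeneous harmonic extensions of orthonormal eigenfunctions for the $\lambda_j^\eta$. Then $\lambda_j^\eta-2d=(d+2)\eta m_j^\eta+O(\eta^2)$.

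Each $Z\in\mathcal H$ satisfies $-\Delta_{S^{d-1}}Z=2dZ$ on $\Sigma_\eta$, with Neumann data $O(\eta)$. By the spectral gap, $Z$ is within $O(\eta)$ in $H^1$ of the span of the $H_j^\eta$. The two spaces have equal dimension, so the $Z_j^\eta$ exist. By (F1), $H^\eta_j-Z^\eta_j\to0$ uniformly on $\Sigma_\eta$.

Green's formula gives
$$(\lambda_j^\eta-2d)\int_{\Sigma_\eta}H_j^\eta Z=\int_{\partial\Sigma_\eta}H_j^\eta\,\partial_\nu Z .$$
Divide by $\eta$ and pass to a subsequence. We get $m_j\langle Z_j,Z\rangle=\langle Z_j,MZ\rangle$ for all $Z\in\mathcal H$, where $(Z_j)$ is an orthonormal basis of $\mathcal H$ in $L^2(\Sigma)$. Hence $MZ_j=m_jZ_j$.

Now separate variables for $u_\eta$ in a small fixed ball. The radial factor of a mode of degree $\gamma$ is $r^\gamma(1+O(r^2))$, uniformly in $\gamma$. For $\gamma=0$ it is $1-\mu_\eta r^2/(2d)+O(r^4)$. The modes of degree at least $5/2$ contribute $O(r^{5/2})$ in mean square, and hence pointwise by (F1). This gives (3). The limits $A_j$ are identified by the convergence $w_\eta\to w$. ∎

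If $|X|=e^{-s/\eta}$ then $|X|^{\eta m_j^\eta}=e^{-sm_j^\eta}$. Therefore, as $\eta\to0$, in the same ball and uniformly for bounded $s$,
$$w_\eta(X)=q_s(X)+o(1)|X|^2+O(|X|^{5/2})\qquad\text{when }|X|=e^{-s/\eta}.\tag{4}$$
Likewise, for fixed $s>0$ and $\rho=e^{-s/\eta}$,
$$\rho^{-2}w_\eta(\rho X)=q_s(X)+o(1)(1+|X|^2)\qquad\text{for }|X|\le3/\eta.\tag{5}$$

### 2.4. Capping

We now work in (H) or (Q). A *cap* for a tilt consists of convex functions $\tilde\varphi_k\ge\varphi_k$ that are even in each $x_i$, equal to $1$ near the origin, and equal to $\varphi_k$ outside a compact set. An example is $\max(\varphi_k,1)$. Fix $s>0$ and put
$$\rho=e^{-s/\eta},\qquad\tilde K_\eta=\{y_k>\eta\tilde\varphi_k\text{ for all }k\},\qquad\tilde\Omega=\Omega\cap\rho\tilde K_\eta .$$
Let $p$ be the point with $x=0$ and all $y_k=\eta\rho$. The convex body $\tilde\Omega$ coincides with $p+K$ in a ball about $p$ of radius comparable to $\rho$. Let $\tilde w$ be its function $w$, normalised at $p$.

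**Lemma 2.** *As $\eta\to0$, the bodies $\tilde\Omega$ realise states converging to $q_s$, and*
$$\rho^{-2}\tilde w(p+\rho X)=q_s(X)+o(1)(1+|X|^2)\qquad\text{for }|X|\le2/\eta.\tag{6}$$
*If $q_s$ is positive definite and $w_\eta\ge c_0\rho^2$ on $\{|X|\ge\rho\}$ for a fixed $c_0>0$, then $\tilde\Omega$ is peaked for small $\eta$. This holds in particular if $\Omega$ is peaked and $q_t$ is positive definite for $0\le t\le s$.*

*Proof.* We first show that
$$\|\tilde w-w_\eta\|_{L^\infty(\tilde\Omega)}\le C\eta\rho^2.\tag{7}$$
Flattening the two boundaries, with a cutoff in $y_k$, gives a bi-Lipschitz map $T:\tilde\Omega\to\Omega_\eta$. It is the identity outside $B=B_{C\rho}$ and satisfies $|DT-I|\le C\eta$.

By (5) and (F1), $|\nabla u_\eta|\le C\rho$ in $B$. So $v=u_\eta\circ T$ satisfies $|v-u_\eta|\le C\eta\rho^2$ and
$$\int_{\tilde\Omega}(\nabla v\cdot\nabla\chi-\mu_\eta v\chi)=\int_{\tilde\Omega\cap B}(F\cdot\nabla\chi+f\chi)\qquad(\chi\in H^1(\tilde\Omega)),$$
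with $|F|\le C\eta\rho$ and $|f|\le C\eta$.

Let $\psi$ solve the Neumann problem for $1-\Delta$ with the same right side. Test with $(\psi-k)_+$ for $k\ge0$. The Sobolev inequality, which is uniform for these bodies, gives
$$\|(\psi-k)_+\|_{2d/(d-2)}\le C\eta\rho\,|B\cap\{\psi>k\}|^{1/2}.$$
Stampacchia's iteration then gives $\psi\le C\eta\rho|B|^{1/d}\le C\eta\rho^2$. The same bound holds for $-\psi$.

The function $v-\psi$ satisfies the Neumann condition and $(-\Delta-\mu_\eta)(v-\psi)=(1+\mu_\eta)\psi$. By (F2), the spectral gap of $\tilde\Omega$ is uniform. So its first eigenvalue is $\mu_\eta+O(\eta\rho^2)$, and $v-\psi$ is within $O(\eta\rho^2)$ in $L^2$ of a first eigenfunction. By (F1) the same holds in $L^\infty$. This proves (7), and (6) follows from (5).

Separate variables at $p$. In a fixed ball, and uniformly in $\eta$,
$$\rho^{-2}\tilde w(p+\rho X)=\tilde q(X)+O(|X|^3),$$
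where $\tilde q$ is the new state. Projecting (6) onto $\mathcal H$ on a fixed small sphere shows that $\tilde q\to q_s$.

Suppose $q_s$ is positive definite. The last expansion gives $\tilde w>0$ for $0<|X-p|\le r_1\rho$, with $r_1$ small and fixed. Formula (6) gives $\tilde w>0$ for $r_1\rho\le|X-p|\le2\rho$. Elsewhere, positivity follows from (7) and the assumed bound on $w_\eta$. The last assertion follows from (4) near $0$, and from $w_\eta\to w$ away from $0$. ∎

These arguments are uniform over compact families of tilts and caps, when the neighbourhood and the compact set in the definition of a cap are fixed.

**Lemma 3.** *In (H) or (Q), write $q=\frac12\sum_lb_lX_l^2$. For each face $X_k=0$ take $\varphi_k=\sum_{l\ne k}p_{kl}|X_l|$ with $p_{kl}>0$. The flow is*
$$\dot b=-\kappa\sum_{k,l}p_{kl}(b_l-b_k)(e_l-e_k),\tag{8}$$
*where $\kappa>0$ depends only on the model.*

*Proof.* By (1), $S_q=\sum_lp_{kl}(b_l-b_k)|X_l|$ on the face $X_k=0$. Let $Z=\frac12\sum b_i'X_i^2$ with $\sum b_i'=0$. On the unit sphere of that face, $\int|X_l|^3=2\int|X_l|X_i^2$ for $i\ne k,l$. Hence $\int Z|X_l|$ is a fixed positive multiple of
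$$b_l'+\sum_{i\ne k}b_i'=b_l'-b_k'.$$
The inner product on $\mathcal H$ is a multiple of the Euclidean product of the coefficient vectors. Now apply (2). ∎

Let some of the $p_{kl}$ tend to $0$, and let $s$ be large. Lemmas 2 and 3 give the following.

**Averaging principle.** *In (H) and (Q), the closure of the set of realised states is preserved when one coefficient $c_k$ and any chosen other coefficients are all replaced by their mean. The same holds for states realised by peaked bodies, because (8) preserves positivity.*

## 3. Proof of Theorem 1

We use the model (Q), with $m=d-2$.

### 3.1. A state with negative transverse coefficients

Consider the trapezoids
$$\{0<y_2<\pi,\quad 0<y_1<\pi+t(b-y_2)\},$$
where $b\in\mathbb R$ is fixed and $t\downarrow0$. The square has the double eigenvalue $1$, with eigenfunctions $u_k=\cos y_k$. By the Hadamard–Rellich formula [H], its first-order splitting is given, up to a positive factor, by the matrix
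$$\Big(\int_{y_1=\pi}(\nabla u_k\cdot\nabla u_l-u_ku_l)(b-y_2)\,dy_2\Big)_{k,l}=\begin{pmatrix}\pi(\frac\pi2-b)&2\\2&0\end{pmatrix}.$$
For any $\lambda>2$ we can choose $b$ so that the lower eigenvalue of this matrix is $-\lambda$, with eigenvector $(\lambda,-2)$. Then $\mu$ is simple for small $t>0$, and its eigenfunction tends to $\lambda\cos y_1-2\cos y_2$.

Take the product with $(-1,1)^m$. It follows that every state $(0;c_1,1-c_1)$ with $c_1>1$ is a limit of realised states.

Let $\varepsilon>0$ and $c_1=(1+2\varepsilon)(m+1)/m$. Average $c_1$ with all the $a_i$, and then average $c_1$ with $c_2$. We obtain a body $\Omega$ realising a state within $\varepsilon^2$ of
$$a_i=(1+2\varepsilon)/m,\qquad c_1=c_2=-\varepsilon .$$
For $(\pi_1,\pi_2)\in[-1,1]^2$ use the tilt
$$\varphi_k=\Big(1+\frac{\pi_k}2\Big)\sum_i|x_i|+|y_{3-k}|$$
and the time $s=\varepsilon/\kappa$. By (8), the coefficients of $q_s$ are
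$$a_i=\frac1m+O(\varepsilon),\qquad c_k=\frac{\varepsilon\pi_k}2+O(\varepsilon^2).\tag{9}$$

### 3.2. The cap controls three higher derivatives

Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\mathbb R^d$. Let $\beta$ range over the multi-indices $(4,0),(2,2),(6,0)$ in the variables $Y$.

**Lemma 4.** *As $\eta\to0$,*
$$\eta^{-1}\rho^{|\beta|-2}\,\partial^\beta\tilde w(p)\longrightarrow-4\int_{\partial K}\tilde S\,\partial^\beta\Gamma,$$
*where $\tilde S=\nabla q_s\cdot\nabla\tilde\varphi_k-c_k(\tilde\varphi_k-1)$ on the face $y_k=0$, and $c_k$ are the coefficients of $q_s$.*

*Proof.* Let $h(X)=\rho^{-2}\tilde w(p+\rho X)-q_s(X)$, on the part $V$ of the rescaled body where $|X|<1/\eta$. Let $\Gamma^*(X,X')$ be the sum of $\Gamma(X-X'')$ over the four reflections $X''$ of $X'$ in the faces of $K$. For $X'\in K$ near $0$,
$$h(X')=\int_{\partial V}(\Gamma^*\partial_\nu h-h\,\partial_\nu\Gamma^*)-\int_V\Gamma^*\Delta h .$$
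The boundary integrand vanishes in a fixed ball about $0$. Apply $\partial^\beta$ at $X'=0$, so that the boundary kernel becomes $4\partial^\beta\Gamma$. We estimate the terms.

- We have $\Delta h=O(\rho^2(1+|X|^2))$, and the even extension of $\Delta h$ has derivatives $O(\rho^2)$ near $0$. So the volume term is $o(\eta)$.
- By (6) and (F1), the sphere $|X|=1/\eta$ contributes $O(\eta^{|\beta|-2})=O(\eta^2)$.
- The function $\partial^\beta\Gamma$ is even in $y_1$ and $y_2$. So on the rest of $\partial V$ its normal derivative is $O(\eta|X|^{1-d-|\beta|})$. By (6), the term containing $h$ there is $o(\eta)$.
- On that part of $\partial V$ we have $\partial_\nu h=-\partial_\nu q_s$. Dominated convergence gives the stated limit. ∎

Let $\mathcal F$ be the cone of convex Lipschitz functions $f(x_1,y_1)\ge0$ on $\mathbb R^2$ that are even in $x_1$ and vanish near $0$. Define
$$J(f)=\Big(-\int_{\partial K\cap\{y_2=0\}}x_1\,\partial_{x_1}f\;\partial^\beta\Gamma\Big)_\beta\in\mathbb R^3 .$$

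**Lemma 5.** $J(\mathcal F)=\mathbb R^3$.

*Proof.* The image is a convex cone, so it suffices to prove that it is dense. Integrating out $x_2,\dots,x_m$ reduces the problem to $d=3$. For $x_0,y_0,\delta,t>0$ take
$$f=\max\{0,\ y_1-y_0+t(|x_1|-x_0)_+,\ 2(y_1-y_0)-\delta\}.$$
As $t\to0$, the function $t^{-1}x_1\partial_{x_1}f$ tends to $|x_1|$ times the indicator of $\{|x_1|>x_0,\ 0<y_1-y_0<\delta\}$. Divide by $\delta$, let $\delta\to0$, and integrate in $x_1$. The closure of the image therefore contains
$$\Big(\partial^\beta\sqrt{x_0^2+|Y|^2}\,\Big|_{Y=(y_0,0)}\Big)_\beta=\Big(\frac{3(1-T)(5T-1)}{R^3},\ \frac{3T-1}{R^3},\ \frac{45(1-T)(1-14T+21T^2)}{R^5}\Big),$$
where $R^2=x_0^2+y_0^2$ and $T=y_0^2/R^2$.

Taking $T=0,\frac13,1$ shows that the closure contains
$$(-3,-1,45R^{-2}),\qquad(\tfrac43,0,-40R^{-2}),\qquad(0,2,0)$$
for every $R>0$. Letting $R\to0$ gives $(0,0,\pm1)$. The vectors $(-3,-1)$, $(\frac43,0)$, $(0,2)$ positively span the plane. ∎

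Choose $f_i^\pm\in\mathcal F$ with $J(f_i^\pm)=\pm e_i$. For $\sigma\in[-1,1]^3$ put
$$f_\sigma=\sum_i\big((\sigma_i)_+f_i^++(-\sigma_i)_+f_i^-\big),$$
so that $J(f_\sigma)=\sigma$. Use the cap
$$\tilde\varphi_1=\max(\varphi_1,1),\qquad\tilde\varphi_2=\max\{\varphi_2,\ 1+\tau\lambda f_\sigma(\cdot/\lambda)\}.$$
Here $\tau>0$ is fixed so small that $\tau\lambda f_\sigma(\cdot/\lambda)\le\varphi_2/2$ for all $\lambda>0$ and all parameters.

In the integral of Lemma 4, the complement of a fixed small ball contributes $O(1)$, uniformly in $\lambda$. By scaling and (9), the limit in Lemma 4 is therefore
$$4\tau\lambda^{2-|\beta|}\big(\sigma_\beta/m+O(\varepsilon)+o(1)\big)\qquad\text{as }\lambda\to0.\tag{10}$$

Fix $\varepsilon$, then $\lambda$, then $\eta$, each sufficiently small. We obtain a continuous family of convex bodies with simple $\mu$, indexed by $(\pi_1,\pi_2,\sigma)\in[-1,1]^5$. Translate $p$ to $0$. By reflection,
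$$\tilde w(0,Y)=F(y_1^2,y_2^2)$$
with $F$ analytic near $0$. Consider the map
$$[-1,1]^5\longrightarrow\mathbb R^5,\qquad(\pi_1,\pi_2,\sigma)\longmapsto(F_1,F_2,F_{11},F_{12},F_{111})(0,0),$$
where subscripts denote partial derivatives. By (9) and (10), its $i$-th component has sign $\pm$ on the face where the $i$-th parameter is $\pm1$. So it has nonzero Brouwer degree at $0$. Also $D_x^2\tilde w(0)$ is positive definite for all parameters.

Both statements persist if we evaluate instead at the boundary point $P$ with $x=0$ and $Y=(t,0)$, for a small fixed $t>0$. Put $\xi=y_1-t$. The Taylor coefficients of $\tilde w(0,\cdot)$ at $P$ of the monomials
$$\xi,\quad y_2^2,\quad\xi^2,\quad\xi y_2^2,\quad\xi^3\tag{11}$$
are obtained from the five derivatives of $F$ at $(t^2,0)$ by an invertible triangular matrix. So these coefficients also define a map of nonzero degree.

### 3.3. Bending the face

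For $\gamma\ge1$ close to $1$, intersect each body with
$$\{y_2>|\xi|\cot(\pi/(2\gamma))\}.$$
Near $P$ the new body is the product of $\mathbb R^m$ and a planar wedge of angle $\pi/\gamma$. Use polar coordinates $(r,\vartheta)$ in the wedge, with $0<\vartheta<\pi/\gamma$.

Let $u$ be the first eigenfunction with $u(P)=1$, and put $U=u(0,\cdot)$. By (F3), $D_x^2u$ is negative definite in a fixed neighbourhood of $P$. Moreover, each function $\Delta_Y^jU=((-\Delta_x-\mu)^ju)(0,\cdot)$ is uniformly bounded there and satisfies the Neumann condition.

We use the standard expansion in a wedge [Ko], obtained from Fourier series in $\vartheta$. Suppose $V$ is bounded, satisfies the Neumann condition, and has $\Delta V=O(r^{b-2})$, where $b>0$ stays away from $\gamma\mathbb Z$. Then $V$ is a combination of the functions $r^{j\gamma}\cos j\gamma\vartheta$ with $0\le j\gamma<b$, plus $O(r^b)$.

Apply this to $\Delta_YU$ with $b=3/2$. Subtract particular solutions for the two resulting terms from $U$, and apply it again with $b=7/2$. Uniformly in the parameters and in $\gamma$ near $1$, we get
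$$U=1+\sum_{j=0}^4k_jE_j+O(r^{7/2}),\tag{12}$$
where
$$E_0=r^2,\qquad E_j=r^{j\gamma}\cos j\gamma\vartheta\quad(j=1,2,3),\qquad E_4=r^{2+\gamma}\cos\gamma\vartheta .$$

When $\gamma=1$, the $E_j$ form a basis of the span of the monomials (11). The remainder in (12) is uniform, so (F2) shows that the $k_j$ are jointly continuous in the parameters and in $\gamma\ge1$. Fix $\gamma\in(1,1.1)$ so close to $1$ that $(k_0,\dots,k_4)$ still has nonzero degree. Then *every sufficiently small vector $(k_0,\dots,k_4)$ occurs for some body in the family.*

The functions $a=r^\gamma\cos\gamma\vartheta$ and $b=r^2$ are coordinates in the open wedge, and
$$E_0=b,\quad E_1=a,\quad E_2=2a^2-b^\gamma,\quad E_3=4a^3-3ab^\gamma,\quad E_4=ab .$$
At the interior point $(a,b)=(\frac12,1)$,
$$\partial_a^2(2E_2-E_3)=-4,\qquad\partial_b^2(2E_2-E_3)=-\tfrac12\gamma(\gamma-1)<0 .$$
Add a multiple of $E_4$ to cancel the mixed derivative. Then add multiples of $E_0$ and $E_1$ to cancel the gradient. The result is a function $E=\sum\kappa_jE_j$ with a nondegenerate interior local maximum.

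For small $\delta>0$ choose a body with $k_j=\kappa_j\delta^{3.4-\deg E_j}$. This is possible because $\deg E_j<3.3$. By (12),
$$\delta^{-3.4}\big(U(P+\delta\,\cdot)-1\big)-E\longrightarrow0$$
locally uniformly. The bilaplacian of this difference is $O(\delta^{0.6})$, so the convergence holds in $C^2$ on compact subsets of the open wedge.

Thus, for small $\delta$, the function $U$ has a nondegenerate local maximum at an interior point $Y_*$ near $P$. Since $u$ is even in $x$ and $D^2_xu$ is negative definite there, $(0,Y_*)$ is a nondegenerate interior local maximum of $u$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Let $m=d-3\ge10$. Every body in this section is symmetric in a hyperplane $\{y=\text{const}\}$, and its first eigenfunction is odd under that reflection. We preserve this by making every cut at both ends. The proofs in §2 are unchanged, except that the map $T$ is now the identity outside two balls. It therefore suffices to make the *maximum* of $u$ occur only in the interior.

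### 4.1. A geometric sequence of coefficients

**Lemma 6.** *In the model (H) in $\mathbb R^{m+1}$, the state*
$$a_i=2^{-i}\quad(1\le i\le m),\qquad c=2^{-m}\tag{13}$$
*is a limit of states realised by peaked bodies.*

*Proof.* Starting from $(0;1)$ and averaging $c$ successively with $a_1,\dots,a_m$ gives (13). So it suffices to treat the state $(0;1)$.

This state is realised by the cylinder $\{|x|<1,\ 0<y<\pi\}$, with $u=\cos y$. The cylinder is not peaked. Tilt it by $\varphi=|x|$. By (1), (2) and symmetry, the $a_i$ stay equal, and $\dot a_i$ is a positive multiple of $c-a_i$. So $q_s$ is positive definite for $s>0$, and it tends to $(0;1)$ as $s\to0$.

We claim that $w_\eta$ is nondecreasing in $t=|x|$ and in $y$ on the lower half
$$\{t<1,\ \eta t<y<\pi/2\}.$$
The argument is in the spirit of [R]. By simplicity, $w_\eta$ depends only on $(t,y)$. The functions $g_1=\partial_tw_\eta$ and $g_2=\partial_yw_\eta$ are bounded and satisfy
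$$\Delta g_1+\mu_\eta g_1=(m-1)t^{-2}g_1,\qquad\Delta g_2+\mu_\eta g_2=0 .$$
On $\{t=1\}$ and on $\{y=\pi/2\}$ we have $g_1=0$ and $\partial_\nu g_2=0$. On the cone we have $g_2=\eta g_1$. Differentiating this along rays gives $\partial_\nu(g_1+\eta g_2)=0$.

Test the two equations with the negative parts $g_1^-$ and $g_2^-$, and add. The boundary terms cancel. The axis and the edges have zero capacity, so cutoffs there produce no error in the limit. We obtain
$$\int\Big(|\nabla g_1^-|^2+|\nabla g_2^-|^2+\frac{m-1}{t^2}(g_1^-)^2\Big)\le\mu_\eta\int\big((g_1^-)^2+(g_2^-)^2\big).$$
For small $\eta$ we have $(m-1)/t^2\ge9>\mu_\eta$. Also $g_2\to\sin y$ locally uniformly, so the volume of $\{g_2<0\}$ tends to $0$. The Sobolev inequality then gives $\int|\nabla g_2^-|^2\ge2\mu_\eta\int(g_2^-)^2$. Hence $g_1^-=g_2^-=0$, which proves the claim.

By the claim and (5), $w_\eta\ge c_0\rho^2$ on the lower half where $|X|\ge\rho$. On the upper half $u_\eta\le0$, so $w_\eta\ge1/\mu_\eta$. By Lemma 2 the capped bodies are peaked. Finally let $s\to0$. ∎

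### 4.2. Adding a thin triangular fibre

**Lemma 7.** *Let a peaked body $\Omega'\subset\mathbb R^{m+1}$ realise $(a;c)$ in (H). For all sufficiently small $\theta$, the state $(a;c)$ in (T) is a limit of states realised by peaked bodies in $\mathbb R^{m+3}$.*

*Proof.* Let $\{y=\ell/2\}$ be the mirror plane. Put $h(y)=\min(y,\ell-y,\varepsilon)$ and
$$\Omega^\varepsilon=\{(x,z,y):(x,y)\in\Omega',\ g(z)<\theta h(y)\}.$$
This body is convex and agrees with the model (T) near $0$. As $\varepsilon\to0$, (F2) shows that its first eigenvalue is simple and that its function $w^\varepsilon$ converges uniformly to that of $\Omega'$. By (F3), the second $x$-derivatives converge near $0$. So the states converge to $(a;c)$.

It remains to prove that $w^\varepsilon>0$ in a punctured neighbourhood of $0$ that does not depend on $\varepsilon$. There is $r_1>0$, depending only on $\Omega'$, with the following property for small $\varepsilon$. On $\{|x|\le r_1,\ y\le r_1\}$ the matrix $D_x^2w^\varepsilon$ is positive definite, and $U=w^\varepsilon(0,\cdot)$ satisfies
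$$c/2\le\Delta_YU\le2c,\qquad|U|\le Cr_1^2 .$$
By evenness in $x$, it suffices to show that $U>0$ for $0<y\le r_1/4$. The constants below are independent of $\theta$ and $\varepsilon$.

Let $N(y)$ be the supremum of $|U|$ at heights at most $y$. By (F1), at those heights
$$|\nabla U|\le C\big(N(4y)/y+y\big).$$
The volume below height $y$, divided by the area of the section at height $y$, lies in $[y/3,y]$. By the divergence theorem, the mean of $\partial_yU$ over that section lies in $[cy/6,2cy]$. This mean differs from the derivative of the sectional mean of $U$ by at most $2\theta\sup|\nabla U|$. The section has diameter at most $4\theta y$. Hence at height $y$,
$$\frac c{12}y^2-C\theta\big(N(4y)+y^2\big)\le U\le cy^2+C\theta\big(N(4y)+y^2\big).$$
In particular $N(y)\le Cy^2+C\theta N(4y)$. For small $\theta$, iteration gives $N(y)\le Cy^2$. Then $U\ge(c/12-C\theta)y^2>0$. ∎

### 4.3. A flow that drives $c$ through zero

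We work in (T). Put $\zeta=(x_{m-4},\dots,x_m)\in\mathbb R^5$ and $x'=(x_{m-9},\zeta)\in\mathbb R^6$. For small $\delta>0$ and large $L$, define
$$\varphi_0(x,y)=\max\big\{\tfrac25|x_{m-9}|+\tfrac45y,\ \ |\zeta|,\ \ (\tfrac45+\delta)y\big\},$$
$$\varphi(x,z)=\max\big\{\varphi_0(x,g(z)/\theta)+1.1\,L\,g(z)/\theta,\ \ L|z|/\theta\big\}.\tag{14}$$
The function $\varphi$ is convex and defines a tilt. As $L\to\infty$,
$$\partial_{x_i}\varphi\longrightarrow\mathbf 1_{\{|z|<1.1g(z)\}}\,\partial_{x_i}\varphi_0$$
boundedly and almost everywhere. We use this limit in (1) to define $S_q$ and $M$ for $L=\infty$. On $\partial D$, the condition $|z|<1.1g(z)$ selects an interval compactly contained in the middle third of each side.

**Lemma 8.** *Suppose $q$ is sufficiently close to (13), $\delta$ and $\theta$ are sufficiently small, and $L$ is then sufficiently large. There is $s_*>0$ such that the flow of (14) satisfies*
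$$a_i(s)>0\ \text{ and }\ \dot c(s)<0\quad\text{on }[0,s_*],\qquad c(s_*)=0.\tag{15}$$

*Proof.* Condition (15) is stable under perturbation of $q$ and $M$. So we may take $q$ equal to (13), put $L=\infty$, and pass to the limit $\theta,\delta\to0$.

*The limiting flow.* Parametrise $\partial\Sigma$ by the section $y=1$ of $\partial K$. This introduces the weight $|X|^{-d-2}$ on the right of (2). Both sides of (2), divided by $\theta^2$, converge as $\theta\to0$. Put
$$v(x)=\max\{\tfrac25|x_{m-9}|+\tfrac45,\ |\zeta|\},\qquad\alpha_j=a_j-\frac c3,\qquad S=\sum_j\alpha_jx_j\partial_jv .$$
Take $Z=d\,x_i^2-|X|^2$ in (2). Up to a positive change of the time unit, we get
$$\dot a_i=-\int_{\mathbb R^m}\frac{d\,x_i^2-1-|x|^2}{(1+|x|^2)^{d/2+1}}\,S\,dx=-\int_{\mathbb R^m}\frac{x_i\,\partial_iS}{(1+|x|^2)^{d/2}},$$
where $\partial_iS$ is a measure. Thus $\dot a_i=-\sum_jP_{ij}\alpha_j$, with
$$P_{ij}=\int_{\mathbb R^m}\frac{\delta_{ij}\,x_i\partial_iv+x_ix_j\,\partial_i\partial_jv}{(1+|x|^2)^{d/2}} .$$
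The matrix $P$ is positive semidefinite, because $v$ is convex and even in each variable. Among the $a_i$, only the six coefficients belonging to $x'$ move. Integrating out the other variables replaces the weight by a multiple of $(1+|x'|^2)^{-9/2}$.

Let
$$a=a_{m-9},\quad b=a_{m-4}+\dots+a_m,\quad\alpha=a-\frac c3,\quad\beta=\frac b5-\frac c3 .$$
After another positive change of the time unit,
$$\dot a=-\mathsf A\alpha+\mathsf B\beta,\qquad\dot b=\mathsf B\alpha-\mathsf C\beta,\qquad\dot c=-\dot a-\dot b .\tag{16}$$

*The constants.* Use the variables $\xi=|x_{m-9}|$ and $t=|\zeta|$. The weight becomes $W=t^4(1+\xi^2+t^2)^{-9/2}$ on the positive quadrant. The crease of $v$ is the line $t=T(\xi)=(4+2\xi)/5$. Put $Q=1+\xi^2+T^2$ and
$$I_k=\int_0^\infty\xi^kT^4Q^{-9/2}d\xi,\qquad J_1=\iint_{t<T}\xi\,W,\qquad J_2=\iint_{t>T}t\,W .$$
The Hessian of $v$ in the open quadrant is $(-\frac25,1)\otimes(-\frac25,1)$ times the Dirac mass in $t-T(\xi)$. Therefore
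$$\mathsf A=\frac25J_1+\frac4{25}I_2,\qquad\mathsf B=\frac{8I_1+4I_2}{25},\qquad\mathsf C=J_2+\frac{16I_0+16I_1+4I_2}{25}.$$
Integrate $J_1$ first in $\xi$, and $J_2$ first in $t$. With $I=\int_0^\infty T^4Q^{-7/2}d\xi=(41I_0+16I_1+29I_2)/25$, this gives
$$J_1=\frac1{35}\Big[\Big(\frac{16}{41}\Big)^{5/2}+2I\Big],\qquad J_2=\frac8{105}\int_0^\infty Q^{-3/2}d\xi+\frac4{35}\int_0^\infty T^2Q^{-5/2}d\xi+\frac I7 .$$

The substitution $29\xi+8=15\sqrt5\tan\omega$ gives $Q=\frac{45}{29}\sec^2\omega$. It turns each of the five remaining integrals into the integral of a trigonometric polynomial. With errors below $10^{-5}$,
$$I_0=0.029995,\qquad I_1=0.014703,\qquad I_2=0.013769,$$
$$\int_0^\infty Q^{-3/2}d\xi=0.459531,\qquad\int_0^\infty T^2Q^{-5/2}d\xi=0.183136,$$
and, to the same accuracy,
$$\mathsf A=0.004995,\qquad\mathsf B=0.006908,\qquad\mathsf C=0.097405 .$$

*The trajectory.* Measure the coefficients in units of $2^{-m}$. Initially $(a,b,c)=(512,31,1)$, so $\alpha=511.66\ldots$ and $\beta=5.866\ldots$. From (16), with rounded coefficients,
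$$\dot\alpha=-0.00436\,\alpha-0.02326\,\beta,\qquad\dot\beta=0.00202\,\alpha-0.04965\,\beta .$$
As long as $500\le\alpha\le512$ and $5.86\le\beta\le9$, we have $-2.5\le\dot\alpha<0$ and $0<\dot\beta\le0.75$. These bounds therefore persist for $0\le s\le4$, where $\alpha\ge501$ and $\beta\le5.87+0.75s$. On this interval,
$$\dot c=-(\mathsf B-\mathsf A)\alpha+(\mathsf C-\mathsf B)\beta\le-0.00189\cdot501+0.0906\,(5.87+0.75s)\le-0.41+0.068s<0 .$$
Hence $c(4)\le1-1.64+0.544<0$. So $c$ vanishes at a unique $s_*\in(0,4)$.

On $[0,s_*]$ we have $a\ge\alpha>0$ and $\dot b>0$. By symmetry and the positive semidefiniteness of $P$, the deviations of $a_{m-4},\dots,a_m$ from their mean are multiplied by a common factor in $(0,1]$. Their mean increases, so they all stay positive. ∎

Fix $\delta$, and a body $\Omega'$ from Lemma 6 with state close to (13), as Lemma 8 requires. We next choose $\theta$ small, then a peaked body $\Omega$ from Lemma 7, and then $L$ large. Write
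$$q_*=q_{s_*}=\tfrac12\sum_ia_i(s_*)x_i^2 .$$
This form vanishes on the whole slice $\{0\}\times\mathcal C$. The position of the hot spot in that slice is decided by the first correction in $\eta$.

### 4.4. The correction is smaller on the axis than on the boundary

Let $\Theta=\mathcal C\cap S^2$, and let $\omega_0=(0,0,1)$ be its centre. For every $L\le\infty$, formulas (1) and (14) show that the flux $S=S_{q_*}$ satisfies
$$0\le S\le C|x'|,\qquad S=0\ \text{ where }|x'|<\delta|Y|/2 .\tag{17}$$

**Lemma 9.** *Let $\theta$ be small enough, depending only on $\delta$ and $d$, and let $L$ then be large enough. Let $h$ be a $G$-invariant solution of*
$$\Delta h=0\ \text{ in }K,\qquad\partial_\nu h=-S\ \text{ on }\partial K,$$
*of the form $h=h_0+Z\log|X|$, where $Z\in\mathcal H$ and $h_0$ is homogeneous of degree two with $h_0|_\Sigma\in H^1$. Then $f(\omega)=h_0(0,\omega)$ satisfies*
$$f(\omega_0)<\min_{\partial\Theta}f .$$

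*Proof.* By (17) and (F1), $f$ is continuous on $\overline\Theta$. Let $e_0=1,e_1,e_2,\dots$ be the Neumann eigenfunctions of $\Theta$ that are invariant under the symmetries of $D$. Normalise them to have mean square one, and call their eigenvalues $\Lambda_k$. Write $f=\sum f_ke_k$. We show that $f_1<0$ and that this mode dominates all later ones.

*The eigenfunctions.* After dilation by $1/\theta$, the metric of $\Theta$ converges smoothly to that of $D$. An invariant Neumann eigenfunction of $D$ extends by reflection to the plane. The extension is periodic under the vertex lattice and has sixfold symmetry about a vertex. So the first positive invariant eigenvalue of $D$ is simple, with eigenfunction
$$e^*=-\sum_{i=1}^3\cos2\pi\ell_i,$$
where the $\ell_i$ are the barycentric coordinates. At the centre $e^*=3/2$. On the side $\ell_3=0$ we have $e^*=-1-2\cos2\pi\ell_1$. This is at most $1$, and it is positive on the middle third.

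As $\theta\to0$, the function $e_1$ (with a suitable sign) converges uniformly to a positive multiple of $e^*$. The standard bounds $\theta^2\Lambda_k\asymp k$ and $\sup|e_k|\le C\sqrt k$ hold uniformly for $k\geq1$. Put $\sigma_k=(\Lambda_k+\frac14)^{1/2}$. Then, for some $c_0>0$,
$$\sigma_k-\sigma_1\ge c_0\sqrt k/\theta\qquad(k\ge2).\tag{18}$$

*A formula for $f_k$.* For $k\ge1$ let $h_k(x,r)$ be the mean of $h(x,r\omega)e_k(\omega)$ over $\omega\in\Theta$. Thus $f_k=h_k(0,1)$.

Translate $h$ in an $x$-variable that does not belong to $x'$, and subtract $h$. The result is Neumann harmonic with at most cubic growth, so it is radial in $Y$ by §2.2. Hence $h_k$ depends only on $(x',r)$. It satisfies
$$\Big(\Delta_{x'}+\partial_r^2+\frac2r\partial_r-\frac{\Lambda_k}{r^2}\Big)h_k=\frac{S_k}r,\qquad S_k(x',r)=\frac1{|\Theta|}\int_{\partial\Theta}S\,e_k .$$
Regard $\mathbb R^6\times\mathbb R_+$ as the hyperbolic space $\mathbb H^7$. The equation becomes
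$$(-\Delta_{\mathbb H^7}-9+\sigma_k^2)(r^{7/2}h_k)=-r^{9/2}S_k .$$
The Green function of $-\Delta_{\mathbb H^7}-9+\sigma^2$ at distance $t$ is given by the classical formula
$$\mathcal G_\sigma(t)=\Big(-\frac1{2\pi\sinh t}\frac d{dt}\Big)^3\frac{e^{-\sigma t}}{2\sigma}.$$
The local $L^2$ norms of $r^{7/2}h_k$ and $r^{9/2}S_k$ grow at most exponentially in the hyperbolic distance, at a rate independent of $\theta$ and $k$. Since $\sigma_k$ is large, Green's representation applies:
$$f_k=-\int_{\mathbb H^7}\mathcal G_{\sigma_k}(t)\,r^{9/2}S_k,\tag{19}$$
where $t$ is the distance from $(0,1)$.

By (17), the integrand is supported where $t\ge t_0$, with $t_0>0$ depending only on $\delta$. The function $\mathcal G_\sigma(t)$ is $e^{-\sigma t}$ times a quadratic polynomial in $\sigma$ with nonnegative coefficients. Therefore
$$\mathcal G_{\sigma_k}(t)\le(\sigma_k/\sigma_1)^2\,e^{-(\sigma_k-\sigma_1)t_0}\,\mathcal G_{\sigma_1}(t)\qquad(t\ge t_0).\tag{20}$$

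*Domination.* First define the $f_k$, for $k\geq 1$, by (19) with $L=\infty$. For small $\theta$, the function $e_1$ is bounded below by a positive constant on the part of $\partial\Theta$ that carries $S$. Since $S\ge0$ and $S\not\equiv0$, we get $f_1<0$ and $|S_k|\le C\sqrt k\,S_1$. By (18)–(20),
$$\sum_{k\ge2}|f_k|\sup|e_k|\le C|f_1|\sum_{k\ge2}k^2e^{-c_0t_0\sqrt k/\theta}=o(|f_1|)\qquad\text{as }\theta\to0 .$$
So $\sum_{k\ge1}f_ke_k$ is a negative multiple of $e^*+o(1)$. Since $3/2>1$, its value at $\omega_0$ is less than its minimum on $\partial\Theta$.

Now fix $\theta$ and let $L\to\infty$. By (17), (19) and (20), the series $\sum_{k\ge1}f_ke_k$ converges uniformly to the series just considered. The strict inequality therefore holds for all large $L$. ∎

### 4.5. Locating the global maximum

All parameters except $\eta$ are now fixed. Let $\Omega_\eta$ be $\Omega$ tilted by (14), with no cap. We show that for small $\eta$ the minimum of $w_\eta$ is not attained on $\partial\Omega_\eta$.

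Suppose to the contrary that there are minimisers $X_\eta=(x_\eta,Y_\eta)\in\partial\Omega_\eta$ along a sequence $\eta\to0$. We pass to subsequences as needed, starting with the one in Lemma 1.

*The critical scale.* Put
$$q_s^\eta=\frac{|X|^2}{2d}+\sum_jA_j^\eta e^{-sm_j^\eta}Z_j^\eta,$$
and let $c^\eta(s)$ be its $c$-coefficient. Then $c^\eta\to c$ in $C^1$ on bounded intervals. By (15), $c^\eta$ has a zero $s_\eta\to s_*$, and
$$c^\eta(s)\ge c_0(s_\eta-s)\qquad\text{on }[0,s_\eta]$$
for some $c_0>0$. Put $\rho=e^{-s_\eta/\eta}$.

*The expansion on the slice $x=0$.* In the region $\{|x|<\delta|Y|/4\}$, the cone $K_\eta$ is the product of $\mathbb R^m$ with a cone in $\mathbb R^3$. So the functions $(H_j^\eta-Z_j^\eta)/\eta$ are Neumann harmonic there. By Lemma 1 and (F1), they are uniformly bounded and uniformly Lipschitz on $\{x=0,\ |Y|=1\}$. Hence (3) gives
$$w_\eta(0,Y)=|Y|^2\big(c^\eta(s)/6+O(\eta)\big)\qquad\text{for }|Y|=e^{-s/\eta},\ \ s_*/2\le s\le2s_* .\tag{21}$$

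By (3) and the $H^1$ bound in Lemma 1, the functions
$$\eta^{-1}\big(\rho^{-2}w_\eta(\rho\,\cdot)-q^\eta_{s_\eta}\big)$$
converge weakly, on bounded sets, to a function $h=h_0+(Mq_*)\log|X|$. Passing to the limit in the weak formulation shows that $h$ satisfies the hypotheses of Lemma 9.

On the slice $x=0$ the form $q^\eta_{s_\eta}$ vanishes. The Lipschitz bounds above make the convergence there uniform for bounded $Y$:
$$\frac{w_\eta(0,\rho Y)}{\eta\rho^2}\longrightarrow\Phi(Y):=|Y|^2\big(k\log|Y|+f(Y/|Y|)\big),\qquad k=-\frac{\dot c(s_*)}6>0 .\tag{22}$$
On the ray through $\omega$, the minimum of $\Phi$ is $-\frac k2e^{-1-2f(\omega)/k}$. By Lemma 9, the minimum of $\Phi$ over $\overline{\mathcal C}$ is therefore negative and is attained only in the open cone $\mathcal C$. In particular $w_\eta(X_\eta)\le-c_1\eta\rho^2$ for some $c_1>0$.

*The minimisers lie on the slice.* Since $\Omega$ is peaked, $X_\eta\to0$. Write $|X_\eta|=e^{-t_\eta/\eta}$.

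The form $q_s$ is positive definite for $s<s_*$, so (4) gives $\liminf t_\eta\ge s_*$. By (3), $|w_\eta|=O(\eta^2\rho^2)$ on $\{|X|\le\eta\rho\}$, so $|X_\eta|\ge\eta\rho$. Hence $t_\eta\to s_*$.

By (4), the function $w_\eta$, rescaled at the scale $|X_\eta|$, converges to $q_*$. Since $w_\eta(X_\eta)<0$, it follows that $|x_\eta|/|X_\eta|\to0$. The body is a cylinder in $x$ near the segment from $(0,Y_\eta)$ to $X_\eta$. By (F3) at this scale, $D_x^2w_\eta$ is positive definite on that segment. Evenness in $x$ now forces $x_\eta=0$.

*Conclusion.* If $|Y_\eta|\ge\rho$, then $c^\eta(t_\eta)\ge c_0\eta\log(|Y_\eta|/\rho)$. So (21) and $w_\eta(X_\eta)<0$ show that $Y_\eta/\rho$ is bounded. By (22), every limit point of $Y_\eta/\rho$ minimises $\Phi$, and so lies in the open cone $\mathcal C$. Then $X_\eta$ is an interior point of $\Omega_\eta$ for small $\eta$. This is a contradiction.

Thus, for small $\eta$, the first eigenvalue of the convex body $\Omega_\eta\subset\mathbb R^{m+3}$ is simple, and $u_\eta$ attains its maximum only in the interior. By the mirror symmetry, the same holds for its minimum. This proves Theorem 2. ∎
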